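# Covering minor-free graphs by O(log log n) spanning trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix r and ε > 0. We prove that every connected, edge-weighted, n-vertex K_r-minor-free graph has O(log log n) spanning trees such that the distance between any two vertices is preserved, up to a factor 1+ε, in one of them. Even for planar graphs, the best previous bounds were O(log n) trees for constant stretch and O(log² n) trees for stretch 1+ε. For trees that need not be subgraphs, we show that a number of trees polynomial in 1/ε and independent of n suffices. The previous bound independent of n was exponential in 1/ε. Both proofs start from the device that van den Heuvel, Kierstead and Quiroz used to colour exact distance graphs.

## 1. Introduction

Let G = (V,E) be a connected n-vertex graph with positive edge lengths and shortest-path metric d. A *tree cover with stretch t* is a family of edge-weighted trees containing V such that, for all u,v ∈ V,

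- every tree T in the family has d_T(u,v) ≥ d(u,v), and
- some tree T in the family has d_T(u,v) ≤ t·d(u,v).

The cover is *spanning* if its trees are spanning trees of G. Spanning covers are the version used for routing and for reporting paths.

### Previous results

The best bounds known for K_r-minor-free graphs, with r fixed, are as follows.

| Spanning | Stretch | Number of trees | Source |
|---|---|---|---|
| yes | 3 | O(log n) | Gupta, Kumar and Rastogi [2], via path separators |
| yes | 1+ε | O(ε⁻¹ log² n) | Elkin and Shabat [3] |
| no | 1+ε | 2^{O(1/ε)} | Chang et al. [7] |
| no | 1+ε | O(ε⁻³ log(1/ε)), planar graphs only | Chang et al. [6] |
| no | O(1) | 3 | Le, Pham, Than and Tran [9] |

Elkin and Shabat [4] recently improved the trade-off between the stretch and r for spanning covers, but their bounds retain a factor of at least log n. A constant number of spanning trees is known to suffice for graphs of bounded doubling dimension [5].

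This leaves two problems.

1. Do o(log n) spanning trees suffice for constant stretch, even in planar graphs? The O(log n) bound dates from 2001.
2. Do minor-free graphs have (1+ε)-stretch tree covers of size polynomial in 1/ε and independent of n? The exponential dependence is singled out in [3, 5].

### New results

We answer both affirmatively. Throughout, r ≥ 4, 0 < ε ≤ 1/2 and n ≥ 16.

**Theorem 1.** Every connected n-vertex K_r-minor-free graph has a spanning tree cover with stretch 1+ε and
$$O_r\big(\varepsilon^{-(r+1)}\log^2(1/\varepsilon)\cdot\log\log n\big)$$
trees. For planar graphs the exponent r+1 can be replaced by 5. For every t ≥ 2 there is also a spanning tree cover with stretch t and O_r(1 + log log n / log t) trees.

**Theorem 2.** Every connected K_r-minor-free graph has a tree cover with stretch 1+ε consisting of O_r(ε^{−(r−1)} log(1/ε)) trees with vertex set V.

The exponent in Theorem 1 is optimal up to an additive constant.

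**Proposition 3.** There are K_r-minor-free graphs with log log n = O_r(log(1/ε)) in which every spanning tree cover with stretch 1+ε has Ω_r(ε^{−(r−3)}) trees.

For fixed r and ε, storing a lowest-common-ancestor structure for each tree of Theorem 1 gives a path-reporting distance oracle with stretch 1+ε. It uses O(n log log n) words and answers a query in time O(log log n) plus the number of reported edges. The corresponding bounds in [3] are O(n log² n) and O(log n).

We do not decide whether a constant number of *spanning* trees suffices for constant stretch.

### Method and credit

To colour exact distance graphs, van den Heuvel, Kierstead and Quiroz [1] fix an order of small weak colouring number and colour greedily along it. Each vertex then receives the colour of the least vertex in a ball around it. Two nearby balls have either the same minimum or minima of different colours.

We apply this rule to neighbourhoods of *paths* in a contraction of G (Lemma 7). This handles one distance scale, and Theorem 2 follows quickly. Weak colouring orders were used for neighbourhood covers in [11] and were brought to weighted graphs by Bourneuf and Pilipczuk [10].

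For Theorem 1, one spanning tree must serve many scales. We show that it can, provided the scales differ by polylogarithmic factors. The scales then fall into O(log log n) classes. The main new steps are a cover by separated connected sets (Lemma 8) and a way to build several trees jointly (Section 7). We also adapt cluster aggregation [14], buffered cop decompositions [7], and the idea from [5] of preserving one shortest path through each cluster.

## 2. Preliminaries

All graphs below have at most n vertices. For a vertex set S, let d_S be the metric of G[S]. The *diameter* of S always means the diameter of G[S]. The *mesh* of a partition is the largest diameter of a part. Let N_ρ(S) be the set of vertices at distance at most ρ from S. Put
$$L=\lfloor\log_2 n\rfloor+1,\qquad J=\lceil 64\ln n\rceil+1 .$$

In a graph with ordered vertices, x is *weakly q-reachable* from y if x is the least vertex of some x–y path with at most q edges. We use two published results.

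**Fact A** [12]. For each q, every K_r-minor-free graph has a vertex order in which O_r(q^{r−1}) vertices are weakly q-reachable from each vertex. For planar graphs the bound is O(q³).

**Fact B** [13]. The balls of a K_r-minor-free graph form a set system of VC-dimension less than r. Hence, by the Sauer–Shelah lemma, they have at most (|A|+1)^r distinct intersections with any vertex set A.

Fact B extends to weighted graphs: perturb the lengths to rationals and subdivide the edges, which creates no K_r minor.

## 3. Aggregating cells along shortest paths

Consider the following game. Each element x of a set Ω, with |Ω| ≤ n, has a finite sequence σ_x of elements of Ω that starts with x. Initially no element is claimed. The *free part* F(x) of an unclaimed x is the set of elements in the longest initial segment of σ_x that has no claimed element. In one *round* we choose unclaimed elements with pairwise disjoint free parts and claim all of those parts.

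**Lemma 4.** All of Ω can be claimed in at most J rounds.

*Proof.* We follow the edge-counting analysis of Luby's algorithm [15]. Form a graph on the unclaimed elements, joining x and y when F(x) and F(y) meet. Let e be its number of edges. Free parts only shrink, so new edges never appear.

List the neighbours of x in the order in which σ_x first meets their free parts, breaking ties arbitrarily. Let k(x,y) be the number of entries from y to the end of this list, inclusive. If y is chosen, then the corresponding k(x,y) edges at x disappear.

Order the unclaimed elements at random, and choose those that precede all their neighbours. For adjacent x and y, consider the event that y comes first among x, y and all their neighbours. It has probability at least 1/(deg x + deg y), and it implies that y is chosen. For each x, at most one such event occurs. So the expected number of edges that disappear is at least
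$$\frac12\sum_{(x,y)}\frac{k(x,y)}{\deg x+\deg y},$$
where the sum is over ordered adjacent pairs.

Write each edge as (x,y) with deg x ≥ deg y. At most Σ_x deg x/4 = e/2 edges have k(x,y) ≤ deg x/4. Every other edge contributes at least 1/8 to the sum. Thus some choice removes at least e/32 edges. After ⌈64 ln n⌉ rounds no edge remains, and one more round claims everything. ∎

Now let K be a weighted graph, let U ⊆ V(K), and let g: U → [0,∞). Suppose V(K)∖U is partitioned into connected *cells*. For x ∉ U, let h(x) be the minimum of length(P) + g(y) over paths P from x that meet U only in their last vertex y. Assume that h is finite.

**Lemma 5.** There are directed paths in K−U, called *highways*, each with an *exit edge* at its last vertex, satisfying the following.

(a) Every highway is a shortest path in K−U, and every cell meets exactly one highway. Call the union of the cells met by a highway its *territory*.

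(b) Starting at any x ∉ U and repeatedly taking the exit edge of the current territory, one reaches a vertex y(x) ∈ U.

(c) Suppose a subgraph F of K contains all highways and exit edges. Suppose also that F joins any two vertices of a cell, inside their territory, by a path of length at most ℓ. Then F contains an x–y(x) path of length at most
$$h(x)-g(y(x))+2J\ell .$$
Apart from y(x), this path stays in the territories visited in (b).

*Proof.* For each cell C, choose a path P_C attaining h at some vertex of C. Let σ_C be the sequence of cells that P_C visits, and apply Lemma 4. When C is chosen, take as a highway the longest initial part of P_C that avoids U and all cells claimed in earlier rounds. The next edge of P_C is its exit edge.

Each cell is claimed once, so it meets exactly one highway. Each exit edge leads to U or to a territory from an earlier round. This proves (b) and shows that at most J territories are visited.

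Put h = g on U. Then h decreases at unit rate along each P_C, and |h(a)−h(b)| ≤ d_{K−U}(a,b) for a,b ∉ U. Hence highways are shortest paths in K−U.

For (c), in each visited territory move to a highway vertex in the current cell, then follow the highway and its exit edge. The first move costs at most ℓ and raises h by at most ℓ. The second costs exactly the decrease in h. ∎

## 4. One scale

In this section G is K_r-minor-free, ρ > 0, and 𝒞 is a partition of V into *cells*, of mesh at most ρ/(2J).

**Lemma 6.** There is an integer λ = λ(r) and a partition 𝒫 of V into unions of cells, of mesh at most λρ, with the following property. Let H be the unweighted graph on 𝒫 in which two parts are adjacent if an edge of length at most ρ joins them. Then any two vertices at distance at most ρ in G lie in parts at distance at most λ in H.

*Proof.* We adapt the buffered cop decomposition of [7] so that it respects 𝒞, and then split it as in [10]. First delete all edges longer than ρ. This changes no distance inside a cell.

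**The recursion.** We assign cells to sets called *supernodes*. A call receives a component D of the unassigned vertices and a list of supernodes. The listed supernodes are connected and pairwise adjacent, and they contain all neighbours of D. We start with each component of G and the empty list. A call performs one of two steps.

*Creation.* Suppose every listed supernode is adjacent to D. There are then at most r−2 of them, since together with D they form a clique minor. Choose v ∈ D. For each listed supernode, take a shortest path in G[D] from v to a neighbour of that supernode. These paths, together with v, form a *skeleton*. The cells meeting the skeleton form a new supernode X, which we add to the list. Write D_X = D.

*Growth.* Otherwise, drop from the list a supernode X that is not adjacent to D. Let U be the set of neighbours of D that lie in listed supernodes younger than X. Let Z be the union of the cells of D that contain a vertex within distance ρ of U in G[D∪U]. Apply Lemma 5 to G[Z∪U] with g = 0, and add each x ∈ Z to the supernode containing y(x). Here h ≤ 2ρ, so by Lemma 5(c), x is within distance 3ρ of y(x) inside that supernode.

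After either step, recurse on each component of the unassigned part of D with the new list. The invariants persist. The recursion terminates because each step shrinks D or shortens the list.

Along a chain of calls, a supernode grows only when an older listed supernode is dropped. This happens at most r−2 times. The neighbours of a call's set D were all assigned earlier in the same chain. Therefore every vertex of a final supernode X is within distance 3rρ of its skeleton in G[X].

Also X ⊆ D_X, and all neighbours of D_X lie in supernodes older than X. So a path that meets X and no older supernode lies in D_X.

**Claim.** Let P be a path of length at most ρ from a vertex v of a supernode Y to a different supernode X. Suppose X is the oldest supernode that P meets. Then X was on the list when Y was created.

Indeed, v ∈ D_X ∩ D_Y, so both creations lie in the chain of calls whose sets contain v. Suppose X was dropped between them, in a call with set D. The final supernode X is disjoint from D, so P leaves D. The first vertex of P outside D lies in a listed supernode. That supernode is not X, which is not adjacent to D, and it is not older than X. So the vertex lies in U. Then v ∈ Z was assigned in this call, contradicting v ∈ D_Y. The claim follows.

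**The parts.** For each supernode X, choose a maximal set of *centres* on its skeleton at pairwise distance greater than ρ in G[X]. They lie in distinct cells. Apply Lemma 5 to G[X], with U the union of these cells and g = 0. Give each centre its own cell and all vertices x for which y(x) lies in that cell. This defines 𝒫. Each part has radius at most aρ about its centre, where a = 3r+3.

**Distances in H.** Order the parts so that those in older supernodes come first. Say that v *sees* a part A along a path P if A is the earliest part met by some subpath of P with end v.

We count the parts A that v sees along paths of length at most ρ. By the claim, there are at most r−1 choices for the supernode X containing A. The centre of A is within distance (a+1)ρ of v in G[D_X]. The skeleton of X consists of fewer than r shortest paths of G[D_X], and centres on each are more than ρ apart. So v sees at most c = r²(2a+3) parts.

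Finally, suppose that P has length at most ρ and that every vertex of P sees at most k parts along P. We show by induction that the parts containing its ends have H-distance at most 2^k−2. Every vertex of P sees the earliest part A on P, and it also sees its own part. This settles k = 1. For k > 1, the subpaths before the first visit to A and after the last visit satisfy the hypothesis with k−1. The distance is therefore at most 2(2^{k−1}−2)+2 = 2^k−2.

Take λ = max(2a, 2^c). ∎

Put κ = (λ+1)². A set B with a *root* z ∈ B is said to *capture* a path P at precision ρ if
$$N_\rho(P)\subseteq B\qquad\text{and}\qquad d_B(z,P)\le\kappa\rho .$$

The next lemma is where the idea of [1] enters.

**Lemma 7.** Let Δ ≥ 2κρ. There is a family of rooted *clusters*, coloured with m = O_r((Δ/ρ)^{r−1}) colours, such that:

- every cluster is a union of cells and has diameter at most 4Δ;
- clusters of the same colour are disjoint;
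- every path of length at most Δ is captured by some cluster at precision ρ.

For planar graphs, m = O((Δ/ρ)³).

*Proof.* Take 𝒫 and H from Lemma 6. Let H⁺ ⊇ H be the minor of G obtained by contracting each part. For a path P of length at most Δ, let S(P) be the set of parts within H-distance λ of a part meeting P. The union of these parts contains N_ρ(P). Inside this union, every vertex is within distance (λ+1)λρ + λρ ≤ κρ of P.

Any subpath of P splits greedily into at most 2⌈Δ/ρ⌉+1 pieces, each either a single edge or of length at most ρ. By Lemma 6, the graph H⁺[S(P)] therefore has diameter at most q = λ(2⌈Δ/ρ⌉+3).

Order H⁺ by Fact A with parameter 2q. Colour it greedily with m colours, so that each part differs in colour from all other parts weakly 2q-reachable from it. Define
$$\mu(P)=\min S(P).$$
For each value X of μ, let B_X be the union of all parts in all sets S(P) with μ(P) = X. Give B_X the colour of X and any root in X.

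Then B_X captures every such P, and its radius about the root is at most Δ + 2κρ ≤ 2Δ. Suppose that S(P) and S(P′) share a part and that μ(P) < μ(P′). Then μ(P) is weakly 2q-reachable from μ(P′), so their colours differ. Hence clusters of the same colour are disjoint. ∎

## 5. Proof of Theorem 2

From now on, scale G so that its shortest edge has length 1, and put
$$\delta=\frac{\varepsilon}{2(4\kappa+7)} .$$

We combine scales in the standard way (compare [6, 8, 9]). Let M be the least power of 2 that is at least 40/δ. We build one tree for each integer j with 0 ≤ j < log₂ M and each of the m = O_r(δ^{−(r−1)}) colours. Put Δ_i = 2^j M^{i−1} and ρ_i = δΔ_i.

For each i ≥ 1, up to a sufficiently large value, apply Lemma 7 with Δ_i, ρ_i and singleton cells. The *core* of a cluster B is the union of the paths of length at most Δ_i that it captures. The ρ_i-neighbourhood of the core lies in B. So cores of the same level and colour are more than ρ_i apart.

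Fix a colour. Start with singleton sets, each being its own representative. At level i, for each core of this colour, merge all current sets that meet the core. By induction, any two vertices of a level-i set are within distance 4Δ_i + 10Δ_{i−1} ≤ 5Δ_i in G. No level-(i−1) set meets two cores, since 5Δ_{i−1} ≤ ρ_i.

In each merge, choose a core vertex z′ within distance κρ_i of the cluster's root. The representative of the old set containing z′ becomes the new representative. Join it to the other old representatives by edges whose lengths are the distances in G. At the end, complete the resulting forest to a tree T with further such edges. Then d_T ≥ d. Each vertex is within T-distance Σ_{k≤i} 5Δ_k ≤ 10Δ_i of its level-i representative.

Given u ≠ v, choose j and i with Δ_i/2 < d(u,v) ≤ Δ_i. Choose the colour of a cluster that captures a shortest u–v path. In the corresponding tree, u is within distance d(u,z′) + 20Δ_{i−1} of the level-i representative, and likewise for v. Since z′ is within distance 2κρ_i of the path,
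$$d_T(u,v)\le d(u,v)+4\kappa\rho_i+40\Delta_{i-1}\le(1+\varepsilon)\,d(u,v).$$
There are m log₂ M trees. ∎

## 6. Nested connected clusters

For spanning trees we need nested *connected* clusters. The cores above are separated but need not be connected. The clusters are connected but need not be separated. The next lemma gives both properties, at a polylogarithmic cost in diameter.

**Lemma 8.** There is Λ = L^{O_r(1)} such that, for every σ > 0, the graph G has 2^r families of vertex sets with these properties:

- every set has diameter at most Λσ;
- distinct sets of one family are at distance greater than σ in G;
- every ball N_{2σ}(v) is contained in some set.

*Proof.* We prove the following statement by induction on s ≥ 2.

> For every integer D ≥ 1, the vertices of an unweighted K_s-minor-free graph H can be covered by 2^{s−2} families of sets of diameter (DL)^{O_s(1)}, where distinct sets of one family are at distance greater than D.

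This suffices. Apply Lemma 6 with singleton cells and ρ = 5σ, and apply the statement to the resulting H with s = r and D = λ. The preimages in G of the sets of one family are more than 5σ apart. Replace each preimage by its 2σ-neighbourhood.

For s = 2 there are no edges, and singletons work. Let s > 2, and assume that H is connected. As in [16], we cut a breadth-first tree into bands. Put E = DL and w = 3E. Band j consists of the vertices with depth in [jw, (j+1)w−1]. Band 0 has diameter at most 2w, and we use it as a single set.

Fix j ≥ 1. Let e(v) be the distance from the depth of v to the interval [jw, (j+1)w−1]. Put b = E+2D and D′ = 2Lb. Start with W equal to band j. While some x,y ∈ W satisfy
$$d_H(x,y)\le D\qquad\text{and}\qquad d_{H[W]}(x,y)>D',$$
add a shortest x–y path of H to W. For each vertex p of that path, also add all descendants of p of depth less than jw and all ancestors of p of depth at least (j+1)w. Each step enlarges W, so the process stops.

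We claim that the following holds throughout:

> (∗) If v ∈ W and e(v) ≥ kD for an integer k with 0 ≤ k ≤ L, then at least 2^k vertices are within distance kb of v in H[W].

Since 2^L > n, property (∗) implies that e < E on W. It holds initially, it is trivial for k = 0, and it persists for old vertices.

Let v be added in a step for the pair x,y, with e(v) ≥ kD and k ≥ 1. Some vertex p of the added path has e(v) ≤ e(p) < E+D and is joined to v in the new W by a tree path of length at most e(p). Thus x and y are within distance b of v in the new W, and e(x), e(y) ≥ (k−1)D. In the old W, their balls of radius (k−1)b each have at least 2^{k−1} vertices. These balls are disjoint, because x and y were more than D′ apart. This proves (∗).

Consider the final set W. Let A be the set of vertices outside W of depth less than jw. It contains the root of the breadth-first tree and is closed under taking parents, so it is connected. The tree path from any vertex of W towards the root stays in W until it enters A, which takes at most w+2E = 5E steps.

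A breadth-first search in H[W] from the neighbours of A therefore partitions W into connected sets of radius at most 5E, each adjacent to A. Contract these sets in H[W]. The resulting graph has no K_{s−1} minor, since A would extend it to a K_s minor of H.

Apply the induction hypothesis to this graph with D′ in place of D, and take preimages. They have diameter (DL)^{O_s(1)}. Sets of one family are more than D′ apart in H[W], and hence more than D apart in H by the stopping rule.

Finally, e < E shows that the sets W arising from different bands of the same parity are more than D apart. So we may combine their families index by index. This only doubles the number of families. ∎

Fix
$$M\ge 200J\Lambda/\delta,\qquad \Delta_i=\Delta_1M^{i-1},\qquad \rho_i=\delta\Delta_i ,$$
where Δ₁ > 0 is arbitrary. Fix I ≥ 2 with Δ_{I−1} at least the diameter of G. A *hierarchy* is a sequence of partitions ℬ₀, …, ℬ_I into rooted sets, each partition refining the next. We require that ℬ₀ consists of singletons, that ℬ_I = {V}, and that ℬ_i has mesh at most 4Δ_i. Let m be the number of colours in Lemma 7 when Δ/ρ = 1/δ.

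**Lemma 9.** There are 2^r m hierarchies such that, for 1 ≤ i < I, every path of length at most Δ_i is captured at precision ρ_i by a member of ℬ_i in one of them.

*Proof.* For each i, apply Lemma 8 with σ = Δ_i. Fix one of the 2^r family indices and use it at every level.

Let 𝒞₀ consist of singletons. Obtain 𝒞_i from 𝒞_{i−1} by merging, for each set of the level-i family, all parts that meet it. By induction, 𝒞_i has mesh at most ΛΔ_i + 4ΛΔ_{i−1} ≤ 2ΛΔ_i. No part of 𝒞_{i−1} meets two sets of the family, because 2ΛΔ_{i−1} ≤ Δ_i.

For each K ∈ 𝒞_i, apply Lemma 7 to G[K] with parameters Δ_i and ρ_i, using the parts of 𝒞_{i−1} in K as cells. This is allowed because 2ΛΔ_{i−1} ≤ ρ_i/(2J).

Now fix one of the m colours. For 1 ≤ i < I, let ℬ_i consist of the level-i clusters of that colour, together with the members of ℬ_{i−1} disjoint from them. Inductively ℬ_{i−1} refines 𝒞_{i−1}, so each level-i cluster is a union of members of ℬ_{i−1}. Hence ℬ_i is a partition that coarsens ℬ_{i−1} and refines 𝒞_i. Put ℬ_I = {V}, with any root.

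Let P have length at most Δ_i and contain the vertex u. For some family index, N_{2Δ_i}(u) lies in one part K ∈ 𝒞_i. Then N_{ρ_i}(P) is the same in G[K] as in G, and a cluster constructed in G[K] captures P. ∎

## 7. From a hierarchy to spanning trees

Fix a hierarchy. Say that B ∈ ℬ_i *captures the pair* u,v if d(u,v) ≤ Δ_i and B captures some shortest u–v path of G at precision ρ_i.

**Lemma 10.** There are R = O_r(δ⁻² log(1/δ)) spanning trees of G with the following property. Whenever a member of ℬ_i, with i ≥ 1, captures u,v, one of the trees satisfies d_T(u,v) ≤ d(u,v) + εΔ_i/2.

We first describe a recursive construction that offers several choices at each set. We then make these choices jointly for R copies.

### The construction

A *highway for B* is a path π of G that meets B and is a shortest path in the graph G[B] ∪ π. Given B ∈ ℬ_i and a highway π, we construct a spanning tree T of G[B] ∪ π that contains π and satisfies
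$$d_T(x,y)\le 50\Delta_i\qquad(x,y\in B).\tag{1}$$
We start with B = V and a one-vertex highway. For i = 0 we return π.

Let i ≥ 1, and write Δ = Δ_i, ρ = ρ_i and ℓ = 50Δ_{i−1}. The choice of M gives (2J+4)ℓ ≤ ρ. The *children* of B are the members of ℬ_{i−1} inside B. Let U₀ be the union of the children that meet π, and pass π to each of them as its highway. Let z be the root of B. Choose one of the following *modes*.

- **Mode p**, where p is a vertex of π in B. Put U = U₀ and g(y) = d_B(y,p).
- **Root mode**, available if z ∉ U₀. Let C_z be the child containing z, and give it the one-vertex highway z. Put U = U₀ ∪ C_z, with g = 3Δ on U₀ and g = 0 on C_z.

Apply Lemma 5 to G[B], with the remaining children as cells. Give each such child C the highway Q that meets it. This is a valid highway for C, since G[C] ∪ Q is a subgraph of G[B]−U. All highways of the children are now fixed, independently of any later choice. Recurse on the children.

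The trees of children with a common highway intersect exactly in that highway, so their union is a tree. Add the exit edges. By Lemma 5(b), in mode p we obtain a spanning tree T of G[B] ∪ π.

In root mode we obtain two trees, one containing U₀ and one containing C_z. A shortest path of G[B] between them contains an edge joining them, of length at most 4Δ. Add this edge to obtain T.

### Distances in the tree

By induction, two vertices of the same child have T-distance at most ℓ. Their distance in G[B] is also at most ℓ. Since π is a shortest path in G[B] ∪ π, it follows that
$$d_T(y,y')\le d_B(y,y')+4\ell\qquad(y,y'\in U_0).\tag{2}$$
The tree of a child outside U stays within that child's territory, so Lemma 5(c) applies with this ℓ.

In mode p we have h(x) ≤ d_B(x,p). Lemma 5(c) and (2) give
$$d_T(x,p)\le d_B(x,p)+\rho\qquad(x\in B),\tag{3}$$
which implies (1).

In root mode we have h ≤ 7Δ. So every vertex of B is within distance 8Δ of U in its own tree. Tree distances are at most 5Δ within U₀ and at most Δ within C_z. Hence T-distances in B are at most 21Δ + 4Δ + 17Δ, which proves (1).

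Root mode also satisfies
$$d_T(x,z)\le d_{B\setminus U_0}(x,z)+\rho\qquad\text{whenever } d_{B\setminus U_0}(x,z)\le2\Delta.\tag{4}$$
This is clear for x ∈ C_z. Otherwise h(x) ≤ d_{B∖U₀}(x,z) ≤ 2Δ. Path lengths are nonnegative, so Lemma 5(c) gives g(y(x)) ≤ h(x) + 2Jℓ < 3Δ. Therefore y(x) ∈ C_z, and d_T(x,z) ≤ h(x) + (2J+1)ℓ.

### Choosing the modes

*Proof of Lemma 10.* Run R copies of the construction, choosing modes from the top of the hierarchy downwards. When we reach B, each copy already has a highway for B. These highways may all be different.

In each copy, the vertices of the highway π that lie in B are contained in a subpath of length at most 4Δ. Choose at most 8/δ+1 of them as *portals*, so that each of them is within distance ρ/2 of a portal along π. Add as a further portal a vertex of π in B that is closest to z in G[B]. We use only root mode and the modes p for portals p. So each copy has at most b = ⌈9/δ⌉ modes.

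Let A be the set of all portals of B in all copies, so |A| ≤ Rb. The *type* of a pair u,v captured by B is the list
$$\Big\lceil \tfrac{d(u,v)}{\rho}\Big\rceil,\qquad \Big(\Big\lceil \tfrac{d_B(u,p)}{\rho}\Big\rceil,\ \Big\lceil \tfrac{d_B(v,p)}{\rho}\Big\rceil\Big)_{p\in A}.$$
The entries for u are determined by the intersections of A with at most b balls of G[B] centred at u, and likewise for v. By Fact B, there are at most b(Rb+1)^{2rb} types.

**Claim.** For each type and each copy, some mode guarantees
$$d_T(u,v)\le d(u,v)+(4\kappa+7)\rho$$
for all captured pairs of that type, whatever modes are chosen below B.

Fix a captured shortest path P for each pair. Suppose first that, for some pair of the given type, this copy has a portal p with d_B(p,P) ≤ (2κ+1)ρ. That pair satisfies
$$d_B(u,p)+d_B(p,v)\le d(u,v)+(4\kappa+2)\rho .$$
Every pair of the same type satisfies this inequality with an additional 3ρ. By (3), mode p works.

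Otherwise, consider any pair of the type and its path P. Let P′ be a path in G[B] of length at most κρ from z to P. We show that both paths avoid U₀.

- If P met U₀, some portal would be within distance ℓ + ρ/2 ≤ ρ of P in G. Since N_ρ(P) ⊆ B, the same would hold in G[B].
- If P′ met U₀, the portal closest to z would be within distance κρ + ℓ of z in G[B]. It would then be within distance (2κ+1)ρ of P in G[B].

Both possibilities belong to the first case. So z ∉ U₀, and
$$d_{B\setminus U_0}(u,z)+d_{B\setminus U_0}(z,v)\le d(u,v)+2\kappa\rho\le2\Delta .$$
By (4), root mode works. This proves the claim.

Now choose the mode of B in each copy independently and uniformly at random. A given type is served by no copy with probability at most exp(−R/b). For a suitable R = O(rb² log(rb)),
$$b\,(Rb+1)^{2rb}\exp(-R/b)<1 .$$
So some choice of modes serves every type. Fix such a choice and proceed to the children.

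The tree built for B is a subtree of the final spanning tree of its copy. Since (4κ+7)ρ = εΔ/2, the lemma follows. ∎

### Proof of Theorem 1

Let t ≥ 2, and let M be the least power of t that is at least 200JΛ/δ. For each Δ₁ = t^j with 0 ≤ j < log_t M, apply Lemma 9 with I sufficiently large. Apply Lemma 10 to each resulting hierarchy. This produces
$$2^r\,m\,R\,\log_tM=O_r\!\left(m\,\varepsilon^{-2}\log\tfrac1\varepsilon\cdot\Big(1+\frac{\log\log n+\log(1/\varepsilon)}{\log t}\Big)\right)$$
spanning trees. Here m = O_r(ε^{−(r−1)}), and m = O(ε⁻³) for planar graphs.

Given u ≠ v, let Δ be the least power of t that is at least d(u,v). Then Δ = Δ_i for some j and some i ≥ 1. By Lemmas 9 and 10, one of our trees satisfies
$$d_T(u,v)\le d(u,v)+\varepsilon\Delta/2\le(1+\varepsilon t/2)\,d(u,v).$$
Taking t = 2 gives stretch 1+ε. Taking ε = 1/2 gives stretch 1 + t/4 ≤ t. ∎

## 8. Proof of Proposition 3

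The construction is in the spirit of the lower bound for weak colouring numbers in [17]. Define a rooted tree S(w,q) as follows. It is a single vertex if w = 1 or q = 0. Otherwise its root has the two subtrees S(w,q−1) and S(w−1,q−1), in that order. By induction:

- S(w,q) has depth at most q and has $\sum_{i<w}\binom qi$ leaves;
- every initial segment of its post-order contains at most w vertices that have no parent in the segment.

Take S = S(w,q) with w = r−2 and q = ⌈1/ε⌉−1. Let s₁, …, s_h be its post-order, and let k = Θ_r(ε^{−(r−3)}) be its number of leaves.

The vertices of G are the words of lengths 1, …, h over {1,…,k} that start with 1. Join a word of length j to its prefix of length i by a unit edge whenever s_i is a child of s_j. This graph is connected, and log log n = O_r(log(1/ε)).

To each word of length j, assign a bag containing the word and its prefixes of those lengths i < j for which the parent of s_i has index at least j. These bags form a tree decomposition of width at most w on the tree of words. So G is K_r-minor-free.

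Suppose we are given fewer than k spanning trees. We build a word v of length h letter by letter. When s_j is not a leaf, the k possible extensions to length j are all adjacent to the same two prefixes. A tree contains both of these edges for at most one extension, since otherwise it would contain a 4-cycle. Choose an extension for which no tree contains both edges. When s_j is a leaf, choose any extension.

The prefixes of v form a copy of S. By construction, each of the given trees contains at most one of its k root-to-leaf paths. So some such path P lies in none of them.

Mapping each word of length j to s_j sends edges to edges, and each word has only one prefix of each length. Hence P is the unique shortest path between its ends. Every other path between them is longer by at least 1, and 1 > εq ≥ ε·length(P). So the given trees do not have stretch 1+ε. ∎
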